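# Unboundedly many limit cycles at fixed degree on the torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arnold asked how many limit cycles an equation $dy/dx=f(x,y)$ on the two-torus can have when $f$ is a trigonometric polynomial with a given Newton polygon. We show that there is no bound, already for degree 4 in $x$ and degree 2 in $y$. It follows that the uniform boundedness assertion of Hilbert's 16th problem fails on every smooth compact algebraic surface of positive genus in $\mathbb R^3$.

## 1. Introduction

Let $\mathcal T_{m,n}$ be the space of real trigonometric polynomials of degree at most $m$ in $x$ and at most $n$ in $y$. Consider
$$\frac{dy}{dx}=f(x,y),\qquad (x,y)\in\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2. \tag{1}$$
A *limit cycle* is an isolated closed orbit on $\mathbb T^2$, counted once however many times it winds. Arnold [1, Problem 1984-16] asked how many limit cycles (1) can have for a given Newton polygon of $f$. This is the analogue of Hilbert's 16th problem on the torus.

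**Previous results.**

- Each equation (1) has finitely many limit cycles, since its Poincaré map is an analytic circle diffeomorphism.
- For $f\in\mathcal T_{m,1}$, the substitution $u=\tan(y/2)$ gives a Riccati equation. The Poincaré map is then Möbius, so there are at most two limit cycles. See [8] for the Josephson equation and its perturbations, and [4] for earlier work on cycles on the torus.
- For circle diffeomorphisms $y\mapsto y+P(y)$, with $P$ a trigonometric polynomial, Yakobson [12] bounded the number of isolated periodic orbits in terms of $\deg P$.
- Schurov and Solodovnikov [11] and Huzak and Jardón-Kojakhmetov [7] constructed slow–fast systems on the torus with arbitrarily many cycles, but not within a fixed degree.
- In the plane, Lundberg [9] obtains $m^4$ cycles in degree $12m$. A recent OpenAI preprint [10] announces a finite upper bound in every degree. From that work Gulkanov [6] deduces uniform bounds for generic compact families on the sphere.

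To my knowledge, unboundedness at fixed degree was not known on any surface.

**Theorem 1.** *For every $K$ there is $f\in\mathcal T_{4,2}$ such that (1) has at least $K$ hyperbolic limit cycles.*

Hyperbolic cycles persist under perturbation. So there is no bound for any centrally symmetric Newton polygon containing $[-4,4]\times[-2,2]$. The degree 2 in $y$ is optimal, by the Riccati case.

**Theorem 2.** *Let $F$ be a real polynomial on $\mathbb R^3$, and let $S$ be a compact connected component of $\{F=0\}$ on which $\nabla F\ne0$. If $S$ has positive genus, there is $d$ such that polynomial vector fields of degree at most $d$ tangent to $S$ can have arbitrarily many hyperbolic limit cycles on $S$.*

If the planar bound [10] holds, stereographic projection shows that the conclusion fails for the round sphere. Our proofs use none of the results listed above.

The cycles in Theorem 1 wind many times in the $x$-direction. We make no claim about cycles in a fixed homotopy class, or that the degree 4 is minimal.

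**The idea.** Bobieński and Żołądek [2] obtained infinitely many limit cycles in $\mathbb R^4$ by cancelling the non-oscillating leading term of a Melnikov function. This exposes a hidden term with a non-real exponent, which oscillates. Their exponent comes from a focus in two extra dimensions.

We use the same principle on a surface. Our Melnikov function is a sum, along a long closed orbit, of terms involving a high power of the real root of a cubic. The sum of these terms over all three roots is a polynomial, and summation along the orbit annihilates polynomials up to a constant. What remains involves $\operatorname{Re}\tau^N$ for a *non-real* root $\tau$, and oscillates. The exponent $N$ is a ratio of two contraction rates, so increasing it does not increase the degree.

The slow–fast construction is in the spirit of Guckenheimer and Ilyashenko [5] and of the translated power functions of Dumortier and Roussarie [3].

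## 2. A limit of Poincaré maps

Identify the $y$-circle with $\mathbb P=\mathbb R\cup\{\infty\}$ by $u=\tan(y/2)$. Odd roots of real numbers are taken real. Put
$$\xi(t)=\frac{t^3}{3t^2+3t+1},\qquad \xi'(t)=\frac{3t^2(t+1)^2}{(3t^2+3t+1)^2}.$$
Then $\xi$ is an increasing homeomorphism of $\mathbb R$, and $X=\xi(t)$ is equivalent to
$$1+1/X=(1+1/t)^3. \tag{2}$$
The inverse $t(X)$ is analytic off $\{-1,0\}$ and has a simple pole at infinity. For odd $N\ge5$ and $Q>0$, define a homeomorphism of $\mathbb P$ by
$$h(U)=\xi(QU^{1/N}).$$

**Proposition 3.** *Fix an odd $N\ge5$. There are increasing diffeomorphisms $E_\varepsilon$ of $\mathbb R$, fixing $0$ and smooth in $(U,\varepsilon)$, with $E_0=\mathrm{id}$ and the following properties.*

*(a) $\partial_\varepsilon E_\varepsilon(U)|_{\varepsilon=0}=Ug(U)$, where $g'(0)>0$, $g(U)\to0$ as $|U|\to\infty$, and*
$$|(U\partial_U)^kg(U)|\le C_k\min(1,|U|)\qquad(k\ge0). \tag{3}$$

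*(b) Let $Q>0$ and $\varepsilon\in\mathbb R$, and let $R\in PSL_2(\mathbb R)$ be elliptic. Then $h^{-1}\circ R\circ h\circ E_\varepsilon$ is a uniform limit on $\mathbb P$ of Poincaré maps of equations (1) with $f\in\mathcal T_{4,2}$. Each Poincaré map is written in a coordinate $U=\mathrm{const}\cdot u$ on a circle $x=\mathrm{const}$.*

### Step 1: the equation

Let
$$A(z)=(z+2)z(z-1)(z-2),$$
$$B(z)=\frac43z(z-1)^2+\frac3Nz^2(1-z)+\Big(\frac{13}{15}-\frac4{5N}\Big)z^2(z-1)^2 .$$
Direct computation gives:

| $z$ | $2$ | $1$ | $0$ | $-2$ |
|---|---|---|---|---|
| $A'$ | $8$ | $-3$ | $4$ | $-24$ |
| $B'$ | positive | $-3/N$ | $4/3$ | $-24$ |
| $\nu=B'/A'$ | positive | $1/N$ | $1/3$ | $1$ |

So each of the cubics $A'$, $B'$ has one simple root in each of $(-2,0)$, $(0,1)$, $(1,2)$, and no other roots.

We have $A<0$ on $(-2,0)\cup(1,2)$ and $B>0$ on $(0,1)$. Set $D=-\min_{[-2,0]}A$ and $H=\max_{[0,1]}B$. Then $D\ge -A(-1)=6$, whereas $A\ge-2$ on $[1,2]$.

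Let $\zeta<-2$ solve $B(\zeta)-B(-2)=H$, and put
$$z(x)=\tfrac{2+\zeta}2+\tfrac{2-\zeta}2\cos x,\qquad a=A\circ z,\qquad \alpha=a',\qquad \beta=(B\circ z)'.$$
Let $0<x_1<x_2<x_3<\pi$ be the points where $z=1,0,-2$. Define a continuous, even, $2\pi$-periodic function by
$$G(x)=\begin{cases}a(x),&x\in[0,x_1]\cup[x_2,x_3],\\ B(z(x)),&x\in[x_1,x_2],\\ B(z(x))-B(-2),&x\in[x_3,\pi].\end{cases}$$

Its zeros $0,\pm x_1,\pm x_2,\pm x_3$ cut the circle into seven arcs. On the four *lower* arcs, $G<0$ and $G'=\alpha$. On the three *upper* arcs, $G>0$ and $G'=\beta$. The minimum $-D$ is attained exactly once on each of the two lower arcs not adjacent to $0$, and nowhere else. The maximum $H$ is attained exactly once on each upper arc. These five extrema are nondegenerate.

Let $p_1(x),r_1(x)$ be trigonometric polynomials of degree at most one, to be chosen below. For large $\Lambda$, put
$$p=\sqrt\Lambda\, e^{-\Lambda D}p_1,\qquad r=\sqrt\Lambda\, e^{-\Lambda H}r_1,$$
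$$f=\frac\Lambda2\sin y\,\big[\alpha+\beta+(\alpha-\beta)\cos y\big]+\frac{\varepsilon\sqrt\Lambda}2\sin^2y+p(1+\cos y)-r(1-\cos y).$$
Then $f\in\mathcal T_{4,2}$, and (1) becomes
$$u'=\Lambda u\,\frac{\alpha+\beta u^2}{1+u^2}+\varepsilon\sqrt\Lambda\,\frac{u^2}{1+u^2}+p-ru^2. \tag{4}$$

We use the coordinate $U=e^{-\Lambda G}u$ and let $\Lambda\to\infty$ with everything else fixed. Remove the *windows* $|x|\le\Lambda^{-2/5}$ and $|x\pm x_j|\le\Lambda^{-3/4}$. On the remaining arcs, $\Lambda|G|\ge c\Lambda^{1/5}$ for some $c>0$.

We compute the limit of the transition map across each arc and each window, using two standard facts.

1. If orientation-preserving circle homeomorphisms converge to such a homeomorphism pointwise off a finite set, they converge uniformly.
2. Our error estimates hold while the unknown stays in a fixed compact set. The errors have $L^1$ norm $o(1)$, so a first-exit argument shows that the unknown does stay in a compact neighbourhood of the range of the approximating solution.

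### Step 2: the arcs

On a lower arc, (4) gives
$$U'=pe^{-\Lambda G}+U\Big[\Lambda(\beta-\alpha)\frac{u^2}{1+u^2}+\varepsilon\sqrt\Lambda\frac u{1+u^2}-ru\Big].$$
On an upper arc, with $v=1/u$ and $V=1/U$,
$$V'=re^{\Lambda G}+V\Big[\Lambda(\beta-\alpha)\frac{v^2}{1+v^2}-\varepsilon\sqrt\Lambda\frac v{1+v^2}-pv\Big].$$
For bounded $U$, respectively $V$, the brackets are $O(\Lambda e^{-c\Lambda^{1/5}})$.

By Laplace's method, the first terms have bounded $L^1$ norm. Their integrals tend to $0$ on the two arcs adjacent to $0$. On each other arc, the integral tends to $\sqrt{2\pi/|G''|}$ times $p_1$ or $r_1$, evaluated at the extremum.

A trigonometric polynomial of degree one can take any prescribed values at three distinct points. Hence the transition maps tend to the identity on the arcs adjacent to $0$. On the other five arcs they tend to
$$T_\lambda(U)=U+\lambda\quad\text{(lower arcs)},\qquad S_\lambda(U)=\frac U{1+\lambda U}\quad\text{(upper arcs)},$$
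and the five constants $\lambda$ can be prescribed arbitrarily.

### Step 3: the windows at $\pm x_j$

Consider any of the seven windows. Let $x_*$ be its centre and $\nu>0$ the ratio from the table. The function
$$\Phi(u)=u(1+\nu u^2)^{(1-\nu)/(2\nu)},\qquad \frac{\Phi'}{\Phi}=\frac{1+u^2}{u(1+\nu u^2)},$$
is an odd analytic diffeomorphism of $\mathbb R$. It satisfies $\Phi(u)\sim u$ at $0$ and $|\Phi(u)|\sim\nu^{(1-\nu)/(2\nu)}|u|^{1/\nu}$ at infinity. For $W=e^{-\Lambda a}\Phi(u)$, equation (4) gives
$$\frac{W'}W=\Lambda(\beta-\nu\alpha)\frac{u^2}{1+\nu u^2}+\varepsilon\sqrt\Lambda\frac u{1+\nu u^2}+\frac{(1+u^2)(p-ru^2)}{u(1+\nu u^2)}. \tag{5}$$
In the window, $\Lambda a=O(\Lambda^{1/4})$. So, for $W$ in a compact subset of $\mathbb R\setminus\{0\}$, we have $\log|u|=O(\Lambda^{1/4})$, and the last term of (5) is exponentially small.

Now let $x_*\ne0$. Since $\beta-\nu\alpha=O(|x-x_*|)$, the first two terms of (5) have $L^1$ norms $O(\Lambda^{-1/2})$ and $O(\Lambda^{-1/4})$. Thus $W$ changes by $o(1)$ across the window.

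At the end adjoining a lower arc, $W/U\to1$. At the other end, $\Lambda(G-\nu a)=O(\Lambda^{-1/2})$, so $W\sim\nu^{(1-\nu)/(2\nu)}U^{1/\nu}$. The transition from a lower arc to an upper arc therefore tends to
$$J_\nu(U)=\nu^{(\nu-1)/2}U^\nu,\qquad \nu\in\{1/N,\,1/3,\,1\}.$$
The transition from an upper arc to a lower arc tends to $J_\nu^{-1}$.

### Step 4: the window at $0$

Here $W/U\to1$ at both ends. Also $\beta-\nu\alpha=O(|x|^3)$, so the first term of (5) has $L^1$ norm $O(\Lambda^{-3/5})$.

Define $\psi$ by $\psi(\Phi(u))=u/(1+\nu u^2)$. For $w=\Phi(u)$ we have
$$w\partial_w=\frac{1+\nu u^2}{1+u^2}\,u\partial_u.$$
This operator preserves the class of rational functions of $u$ that have no real poles and vanish at $0$ and $\infty$. Hence
$$|(w\partial_w)^k\psi(w)|\le C_k\min(|w|,|w|^{-\nu}). \tag{6}$$

Put $s=\sqrt\Lambda\,x$, so that $|s|\le\Lambda^{1/10}$. Then $\Lambda a=-\kappa s^2+O(\Lambda^{-3/5})$, where $\kappa=-a''(0)/2>0$. By (6), up to an error of $L^1$ norm $o(1)$, equation (5) is
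$$\frac{1}{W}\frac{dW}{ds}=\varepsilon\,\psi(We^{-\kappa s^2}). \tag{7}$$

Since $\psi$ is bounded, solutions of (7) grow at most exponentially. By (6), the right side is then integrable along each solution. So nonzero solutions have finite nonzero limits at $\pm\infty$.

In the time $\sigma=\int_0^se^{-\kappa s_1^2}ds_1$, equation (7) reads
$$dW/d\sigma=\varepsilon W^2\psi_1(We^{-\kappa s^2}),\qquad \psi_1(w)=\psi(w)/w.$$
The right side and all its $(W,\varepsilon)$-derivatives are continuous on the closed, bounded $\sigma$-interval. Therefore
$$E_\varepsilon:W(-\infty)\mapsto W(+\infty)$$
is an increasing diffeomorphism of $\mathbb R$ that fixes $0$ and is smooth in $(W,\varepsilon)$.

On compact sets of $W$, the right side of (7) has Lipschitz constant $O(e^{-\kappa s^2})$. Gronwall's inequality now shows that the transition across the window tends to $E_\varepsilon$.

Differentiating in $\varepsilon$ gives
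$$g(U)=\int_{\mathbb R}\psi(Ue^{-\kappa s^2})\,ds,\qquad g'(0)=\sqrt{\pi/\kappa}.$$
By (6), $|(U\partial_U)^kg|\le C_k\int\min(|w|,|w|^{-\nu})\,ds$, where $w=Ue^{-\kappa s^2}$. This integral is at most $\sqrt{\pi/\kappa}\,|U|$. For any $L>0$, its part over $|s|\ge L$ is at most $(1+1/\nu)/(\kappa L)$, by changing variable to $w$. Its part over $|s|\le L$ is at most $2L$ and tends to $0$ as $|U|\to\infty$. This proves (a).

### Step 5: composition

The Poincaré map on the circle $x=-\Lambda^{-2/5}$ tends uniformly to
$$J_{1/N}^{-1}S_{\lambda_5}J_{1/3}\circ\big(T_{\lambda_4}S_{\lambda_3}T_{\lambda_2}\big)\circ J_{1/3}^{-1}S_{\lambda_1}J_{1/N}\circ E_\varepsilon .$$
Choose $\lambda_1=-\lambda_5=Q/J_{1/N}(1)$. With $t=QU^{1/N}$, identity (2) gives
$$J_{1/3}^{-1}S_{\lambda_1}J_{1/N}(U)=c(1+1/t)^{-3}=\mathcal M(h(U)),\qquad \mathcal M(X)=\frac{cX}{X+1},$$
for some $c>0$.

The matrix of $T_{\lambda_4}S_{\lambda_3}T_{\lambda_2}$ has lower left entry $\lambda_3$ and diagonal entries $1+\lambda_3\lambda_4$ and $1+\lambda_2\lambda_3$. So it can be any element of $PSL_2(\mathbb R)$ that does not fix $\infty$. Choosing it to be the elliptic element $\mathcal MR\mathcal M^{-1}$ proves (b). ∎

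## 3. The Melnikov function

In the coordinate $X=h(U)$, the $\varepsilon$-derivative of $E_\varepsilon$ at $\varepsilon=0$ is
$$m_Q(X)=\frac{t\,\xi'(t)}N\,g\big((t/Q)^N\big)=X\,n(X),\qquad t=t(X),$$
where
$$n(X)=\frac{3(t+1)^2}{N(3t^2+3t+1)}\,g\big((t/Q)^N\big).$$
The function $n$ is continuous and tends to $0$ at infinity.

For even $q\ge12$, parametrize $\mathbb P$ by
$$X=X_q(\theta)=\frac q\pi\tan\frac{\pi\theta}q,\qquad \theta\in\mathbb R/q\mathbb Z.$$
Nontrivial translations of $\theta$ are elliptic Möbius maps of $X$. In the coordinate $\theta$, the vector field $m_Q$ becomes the continuous function
$$v_q(\theta)=\frac q{2\pi}\sin\frac{2\pi\theta}q\;n(X_q(\theta)).$$
The Melnikov function of the periodic map $\theta\mapsto\theta+1$ is the continuous 1-periodic function
$$M(\theta)=\sum_{j=0}^{q-1}v_q(\theta+j).$$

**Proposition 4.** *For every $K$ there are $N,Q,q$, a number $\mu$, and points $\theta_0<\dots<\theta_K$ in $I=(-1,-\frac12)$ such that the numbers $M(\theta_i)-\mu$ are nonzero and alternate in sign.*

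### A regularized integral

Let $\varphi$ be smooth and 1-periodic with mean zero, and write $\|\varphi\|=\int_0^1|\varphi|$. All successive mean-zero primitives of $\varphi$ are bounded by $\|\varphi\|$.

Let $d\ge0$ be an integer. Call a family of measurable functions $m$ on $\mathbb R$ *bounded of order $d$* if its members are uniformly bounded on $[-2,2]$, are smooth for $|X|\ge2$, and satisfy there
$$|m^{(k)}(X)|\le C_k|X|^{d-k}\qquad(k\ge0)$$
with common constants. An equivalent form of these estimates is $|(X\partial_X)^km|\le C_k'|X|^d$ for all $k$.

Fix a smooth function $\chi$ equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Define
$$\langle m,\varphi\rangle=\lim_{j\to\infty}\int_{\mathbb R} m(X)\varphi(X)\chi(2^{-j}X)\,dX.$$
For compactly supported $m$, this is the ordinary integral.

**Lemma 5.** *On a bounded family, the limit exists and $|\langle m,\varphi\rangle|\le C\|\varphi\|$ with a common $C$. Within such a family, $\langle m,\varphi\rangle$ is continuous under locally uniform convergence of $m$. If $m$ is a polynomial, then $\langle m,\varphi\rangle=0$.*

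*Proof.* For $j\ge1$, the difference between the $j$th and $(j+1)$st integrals is an integral over $2^j\le|X|\le2^{j+2}$. Integrating by parts $d+2$ times bounds it by $C2^{-j}\|\varphi\|$. So the limit is uniform on the family, which gives the first two assertions. For a polynomial of degree $d$, the same integrations by parts apply to the whole $j$th integral and bound it by $O(2^{-j})$. ∎

### Two limits

**Lemma 6.** *For fixed $N$ and $Q$,*
$$\lim_{q\to\infty}\int_0^1M\varphi\,d\theta=\langle m_Q,\varphi\rangle. \tag{8}$$
*For fixed $N$,*
$$\lim_{Q\to\infty}\frac{NQ^N}{g'(0)}\langle m_Q,\varphi\rangle=\langle m_\infty,\varphi\rangle, \tag{9}$$
*where $m_\infty(X)=t^{N+1}\xi'(t)=3X^2(t+1)^2t^{N-3}$.*

*Proof.* The functions $t/X$, $t\xi'(t)/X$ and their reciprocals are smooth for $|X|\ge2$ and analytic at infinity. So $X\partial_X$ is $t\partial_t$ times a function of order $0$. By (3), $n$ has order $0$.

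Also by (3),
$$(t\partial_t)^k\big[Q^Ng((t/Q)^N)\big]=O(|t|^N)$$
uniformly in $Q$. Hence the family $NQ^Nm_Q/g'(0)$ is bounded of order $N+1$. It tends to $m_\infty$ locally uniformly, so Lemma 5 gives (9).

For (8), note that $\int_0^1M\varphi=\int_{\mathbb R/q\mathbb Z}v_q\varphi$. Use the cutoff $\chi(6\theta/q)$ to split $v_q$ into two pieces. One is supported in $|\theta|\le q/3$. The other is supported in $|\vartheta|\le q/3$, where $\vartheta=\theta-q/2$. Since $q$ is even, $\varphi(\theta)=\varphi(\vartheta)$.

The function $\eta(\sigma)=2\pi\sigma/\sin2\pi\sigma$ is smooth and positive on $[-\frac13,\frac13]$. On the first piece,
$$v_q=\frac{\theta\, n(X)}{\eta(\theta/q)},\qquad \theta\partial_\theta=\eta(\theta/q)X\partial_X,\qquad |X|\ge|\theta|.$$
On the second piece,
$$v_q=-\frac{\vartheta\, n(X)}{\eta(\vartheta/q)},\qquad \vartheta\partial_\vartheta=-\eta(\vartheta/q)X\partial_X,\qquad |X|\ge\frac q{\pi\sqrt3}>2.$$
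Thus both pieces, extended by zero to $\mathbb R$, form bounded families of order $1$ as $q$ varies. The first tends locally uniformly to $m_Q$. The second tends locally uniformly to $0$, because $n$ vanishes at infinity. Lemma 5 gives (8). ∎

### The hidden oscillation

*Proof of Proposition 4.* For real $X$, the monic cubic $t^3-X(3t^2+3t+1)$ has the roots $t(X)$, $\tau(X)$ and $\overline{\tau(X)}$. By (2),
$$\tau=\frac1{\omega\rho-1},\qquad \omega=e^{2\pi i/3},\qquad \rho=(1+1/X)^{1/3},$$
with $\tau(0)=0$. Put
$$b_N(X)=X^2(\tau+1)^2\tau^{N-3}.$$
Then $m_\infty+6\operatorname{Re}b_N$ is $3X^2$ times a symmetric polynomial in the three roots. It is therefore a polynomial in $X$, and Lemma 5 gives
$$\langle m_\infty,\varphi\rangle=-6\langle\operatorname{Re}b_N,\varphi\rangle .$$

For real $X\neq0$ we have $|\tau|^{-2}=\rho^2+\rho+1$. So $|\tau|>1$ exactly when $-1<\rho<0$, that is, when $X\in I$.

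For complex $X$ with $|X|>1$, the principal branch of $\rho$ is holomorphic and $|\arg\rho|<\pi/6$. Hence $\operatorname{Re}(\omega\rho)<0$, so $|\tau|<1$ and $|b_N|\le4|X|^2$ there.

By Cauchy's estimates, the functions $\mathbf 1_{\mathbb R\setminus I}\operatorname{Re}b_N$ form a bounded family of order $2$ as $N$ varies. Consequently
$$\Big|\langle m_\infty,\varphi\rangle+6\int_I\varphi\operatorname{Re}b_N\,dX\Big|\le C\|\varphi\|, \tag{10}$$
with $C$ independent of $N$ and $\varphi$.

Fix a compact interval $I'\subset I$ of positive length. On $I'$ we have $|\tau|>1$, so $\min_{I'}|b_N|\to\infty$ as $N\to\infty$. As $X$ crosses $I'$, the point $\omega\rho-1$ moves monotonically along a line that misses the origin. So $\arg\tau$ is strictly monotone. The increment across $I'$ of
$$\arg b_N=(N-3)\arg\tau+2\arg(\tau+1)$$
therefore tends to infinity in absolute value.

Thus, for a sufficiently large odd $N$, there are disjoint open intervals $I_0<\dots<I_K$ in $I'$ on which $|\operatorname{Re}b_N|>C$, with alternating signs. Fix this $N$.

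Choose smooth nonnegative 1-periodic functions $\varphi_0,\dots,\varphi_K,\varphi_*$ of mean one. Take $\varphi_i$ supported in $I_i+\mathbb Z$ and $\varphi_*$ supported in $(-\frac12,0)+\mathbb Z$. Since $\|\varphi_i-\varphi_*\|=2$, estimate (10) shows that the numbers $\langle m_\infty,\varphi_i-\varphi_*\rangle$ are nonzero and alternate in sign.

Now take $Q$ large, and then $q$ large. By Lemma 6, the same is true of
$$\int_0^1M(\varphi_i-\varphi_*)=\int_0^1(M-\mu)\varphi_i,\qquad \mu:=\int_0^1M\varphi_* .$$
So each $I_i$ contains a point $\theta_i$ at which $M-\mu$ has the required sign. ∎

## 4. Proof of Theorem 1

Take the data of Proposition 4. Since $M$ is continuous, we may move the $\theta_i$ slightly so that the sets $\theta_i+\mathbb Z$ avoid the points where $X_q\in\{-1,0,\infty\}$.

Write $hE_\varepsilon h^{-1}$ in the coordinate $\theta$, and let $\widetilde E_\varepsilon$ be its lift to $\mathbb R$ that fixes $0$. As $\varepsilon\to0$, this lift tends uniformly to the identity. Away from the exceptional points it is smooth in $(\theta,\varepsilon)$, and
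$$\widetilde E_\varepsilon(\theta)=\theta+\varepsilon v_q(\theta)+O(\varepsilon^2).$$

Let $R$ be the elliptic map $\theta\mapsto\theta+1-\varepsilon\mu/q$, and put $P_\varepsilon=R\circ\widetilde E_\varepsilon$. By the chain rule,
$$P_\varepsilon^q(\theta_i)-\theta_i-q=\varepsilon\big(M(\theta_i)-\mu\big)+O(\varepsilon^2).$$
Fix $\varepsilon>0$ so small that $P=P_\varepsilon$ has these two properties:

- **(i)** The numbers $P^q(\theta_i)-\theta_i-q$ are nonzero and alternate in sign.
- **(ii)** $\sup_\theta|P(\theta)-\theta-1|<1/(2q)$.

Both properties are open in the uniform topology. By Proposition 3(b), there is $f\in\mathcal T_{4,2}$ whose Poincaré map, in a suitable continuous coordinate $\theta\in\mathbb R/q\mathbb Z$, has a lift $P$ satisfying (i) and (ii). Keeping this coordinate, the same holds for $f+\delta$ for all sufficiently small constants $\delta$.

By (i), each of the $K$ intervals $(\theta_{i-1},\theta_i)\subset I$ contains a solution of $P^q(\theta)=\theta+q$. By (ii),
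$$\tfrac12<P^j(\theta)-\theta<q-\tfrac12\qquad(0<j<q).$$
Since $I$ has length $\frac12$, these $K$ points lie on $K$ *distinct* closed orbits.

It remains to make the orbits hyperbolic. Let $\Delta(y,\delta)$ be the increment over time $2\pi q$ of the solution of $y'=f+\delta$ that starts at $y$ on our section. The variational equation gives $\partial_\delta\Delta>0$. So, by parametric transversality, for almost every $\delta$ we have $\partial_y\Delta\ne0$ wherever $\Delta\in2\pi\mathbb Z$. For a small such $\delta$, the $K$ closed orbits are hyperbolic limit cycles, and $f+\delta\in\mathcal T_{4,2}$. ∎

## 5. Proof of Theorem 2

The surface $S$ is orientable and has positive genus. Collapsing the complement of one handle gives a continuous map of degree one,
$$(\phi_1,\phi_2):S\to S^1\times S^1\subset\mathbb C^2.$$
By the Weierstrass theorem, there are complex-valued polynomials $P_1,P_2$ on $\mathbb R^3$ with $|P_j-\phi_j|<1$ on $S$. Define angles $x,y$ near $S$ by
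$$e^{ix}=P_1/\overline{P_1},\qquad e^{iy}=P_2/\overline{P_2}.$$
The smooth map $\Pi=(x,y):S\to\mathbb T^2$ is homotopic to $(\phi_1^2,\phi_2^2)$, so it has degree $4$.

For $f\in\mathcal T_{4,2}$, put
$$Z_f=|P_1|^{10}|P_2|^4\;\nabla F\times\big(\nabla y-f(x,y)\nabla x\big).$$
The prefactor clears all denominators. So $Z_f$ is a real polynomial vector field, of degree bounded independently of $f$. It is tangent to $S$. Wherever the form $\Pi^*(dy-f\,dx)$ is nonzero, $Z_f$ spans its kernel.

Take $f$ with $K$ hyperbolic cycles, as in Theorem 1. After translating $f$ by a generic element of $\mathbb T^2$, we may assume that $\Pi$ is transverse to each of these cycles $\gamma$. Then $\Pi^{-1}(\gamma)$ is a finite union of circles. Along them the pulled-back form is nonzero and annihilates their tangents, so they are periodic orbits of $Z_f$.

In homology, $\Pi_*[\Pi^{-1}(\gamma)]=4[\gamma]\ne0$. Hence some component $\Gamma$ of $\Pi^{-1}(\gamma)$ maps to $\gamma$ with degree $\ell\ne0$. The map $\Pi$ takes a short transversal to $\Gamma$ diffeomorphically to a transversal to $\gamma$, and it pulls local first integrals back to local first integrals. So the return map of $\Gamma$ is smoothly conjugate to the $\ell$th iterate of the return map of $\gamma$. In particular, $\Gamma$ is hyperbolic.

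Distinct cycles have disjoint preimages, so $Z_f$ has at least $K$ hyperbolic limit cycles on $S$. ∎

## References

1. V. I. Arnold (ed.), *Arnold's Problems*, Springer and PHASIS, 2004. (The problem and its number are cited from memory.)
2. M. Bobieński, H. Żołądek, *A counterexample to a multidimensional version of the weakened Hilbert's 16th problem*, arXiv preprint, 2006; Mosc. Math. J. 7 (2007).
3. F. Dumortier, R. Roussarie, *Multi-layer canard cycles and translated power functions*, J. Differential Equations 244 (2008).
4. E. K. Ershov, *On the number of cycles of some differential equations on a two-dimensional torus*, Differ. Uravn. 27 (1991), 2167–2169. (Full text not consulted.)
5. J. Guckenheimer, Yu. Ilyashenko, *The duck and the devil: canards on the staircase*, Mosc. Math. J. 1 (2001).
6. A. Gulkanov, *A solution of the Hilbert–Arnold problem*, arXiv:2612.11525.
7. R. Huzak, H. Jardón-Kojakhmetov, *Slow-fast torus knots*, arXiv:2103.05989.
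8. Yu. Ilyashenko, D. Ryzhov, D. Filimonov, *Phase-lock effect for equations modeling resistively shunted Josephson junctions and for their perturbations*, Funktsional. Anal. i Prilozhen. 45:3 (2011), 41–54.
9. E. Lundberg, *A quartic lower bound for the Hilbert number*, arXiv:2612.01169.
10. OpenAI, *Uniform bounds for planar polynomial limit cycles*, preprint, September 2026, github.com/openai/math.
11. I. Schurov, N. Solodovnikov, *Duck factory on the two-torus: multiple canard cycles without geometric constraints*, arXiv:1405.3251.
12. M. V. Yakobson, *Number of periodic trajectories for analytic diffeomorphisms of the circle*, Funct. Anal. Appl. 19 (1985), 79–80.
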